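\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\moniker}[1]{{\em (#1)}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}{Lemma}
\def\N{\mathbb{N}} \def\Z{\mathbb{Z}} \def\PP{\mathbb{P}} \def\EE{\mathbb{E}}
\def\cE{\mathcal{E}} \def\cN{\mathcal{N}} \def\eps{\epsilon} \def\phi{\varphi}
\newcommand{\Sta}{{\tt S}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Sharp mixing and logarithmic fluctuations of ARW]{Sharp mixing and logarithmic fluctuations of Activated Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\zeta_c$ be the critical density of Activated Random Walk (ARW) on $\Z^d$. We prove that for $d\geq4$ and every sleep rate, the uniformly driven ARW chain on a ball of radius $r$ and volume $N$ has mixing time $\zeta_cN+\Theta(r^{d-1}\log r)$. We also prove that $n$ particles started at the origin spread over a Euclidean ball of volume $n/\zeta_c$, with an error of exact order $\log n$ in the radius. For $d=3$ the corresponding errors are at most $r^2\log^3r$ and $\log^3n$. The proofs rest on a concentration inequality for the stationary odometer, valid for every base chain and all sleep rates.
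\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Activated Random Walk at its critical density}

A self-organized critical system is supposed to find its own critical point, and then to forget how it got there. Activated Random Walk (ARW) is a model in which both claims can be made precise. \textbf{Active} particles perform random walks, and fall asleep at rate $\lambda$ when alone. A \textbf{sleeping} particle stays put until another particle lands on it. On $\Z^d$ there is a critical density $\zeta_c=\zeta_c(\lambda,d)$: an ergodic configuration of active particles stabilizes if its density is below $\zeta_c$, and fails to stabilize if it is above \cite{RSZ}. It is known that $0<\zeta_c<1$ \cite{RS,ST,AFG}.

Levine and Liang \cite{LL} studied the Markov chain that adds particles one at a time to a ball of volume $N$, with a sink at the boundary. They proved that it mixes by time $(1+o(1))N$. They conjectured that it has cutoff at time $\zeta_cN$, and that its stationary state has density $\zeta_c$. Levine and Silvestri \cite{LS2} conjectured that a point source spreads over a Euclidean ball of the same density.

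In dimension one, the density conjecture was proved by Hoffman, Johnson and Junge \cite{HJJ} and again by Forien \cite{For}. Hoffman, Johnson, Junge and Meisel \cite{HJJM} then proved cutoff on an interval, with error $o(N)$. The stationary density is also understood on the complete graph \cite{JMT,JKM}, and Bristiel and Salez \cite{BS} proved cutoff in separation distance, which occurs at the later time $N$. We are not aware of a published proof of any of the three conjectures on $\Z^d$ for $d\geq2$.

This paper proves them for $d\geq3$, and for $d\geq4$ it finds the \emph{exact order of the error} in the mixing time and in the shape. The shape theorem is the analogue for ARW of the logarithmic bounds for internal DLA (the case $\lambda=\infty$) due to Asselah and Gaudilli\`ere \cite{AG} and Jerison, Levine and Sheffield \cite{JLS}. The difficulty at finite $\lambda$ is that one particle can wake a macroscopic region. We control such avalanches by switching off sleep along the path of a random walk, one site at a time. Each switch is worth at most one particle, and the total cost is a bubble diagram $\sum_yG(y,b)^2$. Dimension four enters for this reason, in agreement with the prediction that ARW behaves like a pinned elastic interface \cite{LDW}.

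Our bounds are probably not sharp for $d=3$, and we prove nothing for $d=2$.

\subsection{The ARW process}

Let $P$ be a Markov chain on $V\cup\{z\}$, where $V$ is finite and every site can reach the absorbing \textbf{sink} $z$. Functions on $V$ are extended by $0$ at $z$, and $\delta_z=0$. Let $G=(I-P)^{-1}$ be the Green function on $V$. An active particle that is alone at $x$ falls asleep with probability $p_x=\lambda_x/(1+\lambda_x)$, and otherwise jumps according to $P(x,\cdot)$. An active particle that is not alone just jumps. Write $\Sta[\sigma]$ for the sleeping configuration eventually reached from $\sigma$. A site is \textbf{visited} if it holds an active particle at some time.

The ARW process with \textbf{uniform driving} is $\sigma_t=\Sta[\sigma_{t-1}+\delta_{x_t}]$, where the $x_t$ are independent and uniform in $V$. Its stationary distribution $\pi$ is the law of $\Sta[1_V]$ \cite{LL}. Let $\tmix(\eps)$ be the first time at which $\sigma_t$ is within total variation distance $\eps$ of $\pi$ for every $\sigma_0$.

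\subsection{Plan of the paper}

The rest of this section collects some general tools. Section~\ref{s.main} proves the concentration inequality (Theorem~\ref{t.conc}) for an arbitrary base chain. Section~\ref{s.ball} applies it to simple random walk on balls in $\Z^d$. For $d\geq4$ we obtain
\[ \zeta_cN+c\,r^{d-1}\log r\;\leq\;\tmix(\eps)\;\leq\;\zeta_cN+C\,r^{d-1}\log r \]
(Theorem~\ref{t.mix}), and logarithmic fluctuations for the point source (Theorem~\ref{t.shape}). Section~\ref{s.conj} states two conjectures.

\subsection{Instructions; Least action; Mass balance}

Each site $x$ carries \textbf{arrows} $a_x(1),a_x(2),\ldots$ with law $P(x,\cdot)$ and Bernoulli$(p_x)$ \textbf{marks} $s_x(0),s_x(1),\ldots$, all independent. The $n$th jump from $x$ goes to $a_x(n)$. A lone particle at $x$ falls asleep if $s_x(n)=1$, where $n$ is the number of jumps made from $x$ so far. We couple all choices of $p=(p_x)$ by generating the marks from uniform random variables.

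For a configuration $M\in\N^V$ of active particles and $v\in\N^V$, let
\[ m(M,v)=M-v+\sum_{y\in V}\sum_{n\leq v(y)}\delta_{a_y(n)}. \]
Call $v$ \textbf{stabilizing} if $m(M,v)(x)\leq s_x(v(x))$ for all $x$. The \textbf{odometer} $u(M)$ counts the jumps made from each site while stabilizing $M$. The \textbf{least action principle} says that $u(M)$ is the smallest stabilizing function \cite{RS,Rol}. (At the first legal jump from $x$ in excess of a stabilizing $v$, there would be at most $s_x(v(x))$ particles at $x$.) The final configuration is $\eta(M)=m(M,u(M))\in\{0,1\}^V$.

Three consequences will be used often.
\begin{enumerate}
\item The odometer increases with $M$ and decreases with the marks.
\item An initial sleeping particle at $x$ is encoded by adding $\delta_x$ to $M$ and setting $s_x(0)=1$. This can only increase the odometer.
\item For $V'\subset V$, the restriction of $u(M)$ to $V'$ is the odometer in $V'$ of $M$ together with the particles that $u(M)$ sends into $V'$. We call this \textbf{locality}.
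\end{enumerate}
We also use the strong Markov property: the instructions not yet read by an exploration are fresh \cite[Proposition 4]{LS1}. The next lemma is the exact sampling argument of \cite{LL}.

\begin{lemma}\moniker{Stationarity}\label{l.stat}
For $M\geq1_V$, the configuration $\eta(M)$ has law $\pi$. The joint law of the differences $u_p(M+k)-u_{p'}(M+k')$, over all $k,k'\in\N^V$ and all $p,p'$, does not depend on $M$.
\end{lemma}

\begin{proof}
Starting from $M$, jump from sites with at least two particles until the configuration is $1_V$. No mark is read, and these jumps are legal for every $M+k$ and every $p$. What remains is to stabilize $1_V+k$ with fresh instructions.
\end{proof}

Let $g\geq0$ and $\phi=Gg$. Summing the definition of $m$ against $\phi$ gives the \textbf{mass balance}
\begin{equation}\label{eq:balance}
\ip{g}{v}=\ip{\phi}{M-m(M,v)}+\cN(v),\qquad
\cN(v):=\sum_y\sum_{n\leq v(y)}\big(\phi(a_y(n))-P\phi(y)\big).
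\end{equation}
Since $\EE\,\cN(u(M))=0$, Lemma~\ref{l.stat} gives
\begin{equation}\label{eq:dhar}
\EE\ip{g}{u(M+\delta_x)-u(M)}=\phi(x)\qquad\text{for }M\geq1_V.
\end{equation}

\begin{lemma}\moniker{Arrow noise}\label{l.noise}
Let $u,u'$ be the odometers of two stabilizations that use the same arrows, with initial configurations independent of the arrows. Let $\Gamma=P(\phi^2)-(P\phi)^2$ and $0<\theta\leq1/\max\phi$. With probability at least $1-4e^{-H}$,
\[ |\cN(u)-\cN(u')|\leq\theta\ip{|u-u'|}{\Gamma}+2H/\theta. \]
\end{lemma}

\begin{proof}
Reveal the marks, the initial configurations and the arrows used by $u$. Then run the second stabilization, revealing new arrows one at a time. A new arrow at $y$ contributes to $\cN$ a centered term $\xi$ with $\EE e^{\pm\theta\xi}\leq e^{\theta^2\Gamma(y)}$. The maximal inequality for supermartingales gives
\[ |\cN(u\vee u')-\cN(u)|\leq\theta\ip{(u'-u)^+}{\Gamma}+H/\theta \]
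with probability at least $1-2e^{-H}$. Now exchange $u$ and $u'$.
\end{proof}

\subsection{Adding one particle}

The bound \eqref{eq:visit} below is a form of the mixing criterion of \cite[Theorem 1.2]{HJJM}. We derive it from an identity that will also give a lower bound on mixing. For a function $h$ of sleeping configurations, let
\[ J_yh(\eta)=\EE h(\Sta[\eta+\delta_y])-\sum_{w\in V\cup\{z\}}P(y,w)\,\EE h(\Sta[\eta+\delta_w]). \]

\begin{lemma}\moniker{Only unvisited sites matter}\label{l.add}
For any configuration $\sigma$,
\begin{equation}\label{eq:add}
\EE h(\Sta[\sigma+\delta_x])-\EE h(\Sta[\sigma])=\sum_yG(x,y)\,\EE\big[1_{\{\sigma\text{ does not visit }y\}}J_yh(\Sta[\sigma])\big].
\end{equation}
The total variation distance from the law of $\Sta[\sigma]$ to $\pi$ is at most
\begin{equation}\label{eq:visit}
\sum_{x,y}G(x,y)\,\PP(\sigma\text{ does not visit }y).
\end{equation}
\end{lemma}

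\begin{proof}
Let $f(x)$ be the left side of \eqref{eq:add}. Then $(I-P)f(y)$ compares adding a particle at $y$ with adding it one step from $y$. By the abelian property we may postpone the addition until $\sigma$ has either stabilized or brought an active particle to $y$. In the latter case a particle added at $y$ jumps at once, so the two additions have the same effect. Hence $(I-P)f(y)$ is the expectation on the right of \eqref{eq:add}.

For \eqref{eq:visit}, take $0\leq h\leq1$ and add the particles of $1_V$ one by one. The visited set only grows, and $\Sta[\sigma+1_V]$ has law $\pi$.
\end{proof}

\section{Concentration of the stationary odometer}\label{s.main}

Fix $g\geq0$, not identically zero, and put $\phi=Gg$ and $X(M)=\ip{g}{u(M)}$. For $k\in\Z^V$ let
\[ Y_k=X(M+k)-X(M), \]
where $M$ and $M+k$ are at least $1_V$. By Lemma~\ref{l.stat} the law of $Y_k$ does not depend on $M$. For $k\geq0$ it is the weighted number of jumps caused by adding $k$ to the stationary state.

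\begin{theorem}\moniker{Concentration of the stationary odometer}\label{t.conc}
Suppose that $G(\phi^2)\leq\beta\phi$ on $V$. Then for all sleep rates, all $k\in\Z^V$ and all $|\theta|\leq1/(100\beta)$,
\[ \big|\log\EE e^{\theta Y_k}-\theta\ip{\phi}{k}\big|\leq50\,\theta^2\beta\ip{\phi}{|k|}. \]
In particular, for an absolute constant $C$ and all $H>0$,
\begin{equation}\label{eq:tail}
\PP\Big(|Y_k-\ip{\phi}{k}|>C\sqrt{\beta H\ip{\phi}{|k|}}+C\beta H\Big)\leq2e^{-H}.
\end{equation}
\end{theorem}

The theorem plays the role of the tree-graph inequalities of percolation \cite{AN}, although ARW has no known BK inequality to supply them. We will compare the mean size of one avalanche under a tilted law with the same quantity at a neighboring site. For an increasing function $F>0$, define
\begin{align*}
\Phi_p(k)&=\EE F(Y_k),\\
\Psi_p(x;k,l)&=\EE\Big[\big(X(M+\delta_x)-X(M)\big)\,F\big(X(M+k)-X(M+l)\big)\Big],
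\end{align*}
with $\Psi_p(z;\cdot,\cdot)=0$. Here and below $M$ is deterministic and large enough that every configuration in sight is at least $1_V$. Its choice is then irrelevant. Let $p^x$ denote $p$ with $p_x$ replaced by $0$.

\subsection{Switching off sleep at one site}

\begin{lemma}\label{l.switch}
For all $p,x,k,l$,
\begin{gather*}
\Phi_p(k-\delta_x)\leq\Phi_{p^x}(k)\leq\Phi_p(k+\delta_x),\\
\Psi_{p^x}(x;k-\delta_x,l+\delta_x)\leq\Psi_p(x;k,l)\leq\Psi_{p^x}(x;k+\delta_x,l-\delta_x).
\end{gather*}
\end{lemma}

\begin{proof}
Write $X,\hat X$ for the systems with $p,p^x$. A site holds at most one sleeping particle, so a function that stabilizes $M'+\delta_x$ for $p$ also stabilizes $M'$ for $p^x$. Thus for every $M'$,
\begin{equation}\label{eq:interlace}
X(M')\leq\hat X(M')\leq X(M'+\delta_x).
\end{equation}
This gives the bounds on $\Phi$. It also shows that the two systems cut the same sequence of jumps into avalanches at interlacing places. Indeed, let
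\[ A(M)=\hat X(M)-X(M)\geq0,\qquad B(M)=X(M+\delta_x)-\hat X(M)\geq0. \]
Then
\begin{align*}
X(M+\delta_x)-X(M)&=A(M)+B(M),\\
\hat X(M+\delta_x)-\hat X(M)&=B(M)+A(M+\delta_x).
\end{align*}
Put $F_M=F(X(M+k)-X(M+l))$. By Lemma~\ref{l.stat} we may shift the term containing $A$ by $\delta_x$:
\[ \Psi_p(x;k,l)=\EE\big[B(M)F_M\big]+\EE\big[A(M+\delta_x)F_{M+\delta_x}\big]. \]
By \eqref{eq:interlace}, both $F_M$ and $F_{M+\delta_x}$ lie between
\[ F\big(\hat X(M+k-\delta_x)-\hat X(M+l+\delta_x)\big)\quad\text{and}\quad F\big(\hat X(M+k+\delta_x)-\hat X(M+l-\delta_x)\big).\qedhere \]
\end{proof}

\subsection{Moving the source}

Sums over $y$ in the rest of this section include the sink.

\begin{lemma}\label{l.move}
If $p_x=0$, then
\begin{align*}
\Psi_p(x;k,l)&\leq\sum_yP(x,y)\big[\Psi_p(y;k+\delta_x+\delta_y,l-\delta_x)+g(x)\Phi_p(k-l+2\delta_x+\delta_y)\big],\\
\Psi_p(x;k,l)&\geq\sum_yP(x,y)\big[\Psi_p(y;k-\delta_x,l+\delta_x+\delta_y)+g(x)\Phi_p(k-l-2\delta_x-\delta_y)\big].
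\end{align*}
\end{lemma}

\begin{proof}
Stabilize $M$, let $n=u(M)(x)$, and let $y=a_x(n+1)$ be the first unused arrow at $x$. Delete this arrow and move the later ones down. By the strong Markov property, the new instructions have the original law and are independent of $y$, whose law is $P(x,\cdot)$. Use primes for the new instructions. Then $u'(M)=u(M)$. A particle added at $x$ after stabilizing $M$ jumps to $y$, so
\begin{equation}\label{eq:step}
X(M+\delta_x)-X(M)=g(x)+X'(M+\delta_y)-X'(M).
\end{equation}
We claim that for every $M'\geq1_V$,
\begin{equation}\label{eq:delete}
u'(M'-\delta_x)\leq u(M')\leq u'(M'+\delta_x+\delta_y).
\end{equation}
Let $v=u(M')$. If $v(x)\leq n$, then $v$ stabilizes $M'-\delta_x$ with the new instructions. If $v(x)>n$, then $v-\delta_x$ does, since all marks at $x$ vanish. This proves the first inequality.

Next let $v=u'(M'+\delta_y)$. If $v(x)<n$, then $v$ stabilizes $M'$ with the old instructions, and otherwise $v+\delta_x$ does. So $u(M')\leq v+\delta_x$. Finally $v+\delta_x\leq u'(M'+\delta_y+\delta_x)$, because an extra particle at $x$ must jump.

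Insert \eqref{eq:step} and \eqref{eq:delete} into the definition of $\Psi_p$, and condition on $y$.
\end{proof}

\subsection{Closing the inequality}

\begin{proof}[Proof of Theorem~\ref{t.conc}]
Since $-Y_k$ has the law of $Y_{-k}$, we may assume $\theta\geq0$. Note that $\phi^2\leq G(\phi^2)\leq\beta\phi$, so $\theta\phi\leq1/100$.

\emph{Upper bound.} First take $F(t)=e^{\theta\bar t}$, where $\bar t$ is $t$ truncated to $[-L,L]$. Let
\[ \psi(x)=\sup_{p,k,l}\frac{\Psi_p(x;k,l)}{\Phi_p(k-l)}. \]
By \eqref{eq:dhar}, $\psi$ is finite and equals $\phi$ when $\theta=0$. Thanks to the truncation, it is continuous in $\theta$. Since $F(t')-F(t)\leq\theta(t'-t)F(t')$ for $t'\geq t$,
\begin{equation}\label{eq:ratio}
\Phi_p(k+\delta_x)-\Phi_p(k)\leq\theta\,\Psi_p(x;\delta_x,-k)\leq\theta\psi(x)\,\Phi_p(k+\delta_x).
\end{equation}

Suppose that $\psi\leq2\phi$. Then \eqref{eq:ratio} gives $\Phi_p(k+\delta_x)\leq e^{3\theta\phi(x)}\Phi_p(k)$ for all $p,k,x$. By Lemmas~\ref{l.switch} and~\ref{l.move},
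\[ \Psi_p(x;k,l)\leq\sum_yP(x,y)\big(\psi(y)+g(x)\big)\,\Phi_p(k-l+5\delta_x+\delta_y). \]
Therefore
\[ \psi(x)\leq\sum_yP(x,y)\,e^{15\theta\phi(x)+3\theta\phi(y)}\big(\psi(y)+g(x)\big)\leq P\psi(x)+g(x)+Q(x), \]
where
\[ Q(x):=\sum_yP(x,y)\big(18\theta\phi(x)+4\theta\phi(y)\big)\big(2\phi(y)+g(x)\big). \]
Using $P\phi+g=\phi$ we get $Q\leq37\theta\phi^2+8\theta P(\phi^2)$. Since $GP\leq G$, this gives $GQ\leq45\theta\beta\phi$, and so
\begin{equation}\label{eq:psi}
\psi\leq(1+45\theta\beta)\phi\leq1.45\,\phi.
\end{equation}
This improves on the assumption $\psi\leq2\phi$. By continuity, \eqref{eq:psi} holds for all $\theta\leq1/(100\beta)$.

Now let $L\to\infty$. Fatou's lemma shows that $\EE e^{\theta Y_k}$ is finite. Then $\Phi_p$ converges by dominated convergence, and Fatou's lemma gives \eqref{eq:psi} for $F(t)=e^{\theta t}$. We use this $F$ from now on.

\emph{Lower bound.} Define $\psi_-$ like $\psi$, with an infimum. The other halves of Lemmas~\ref{l.switch} and~\ref{l.move} give
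\[ \psi_-(x)\geq\sum_yP(x,y)\,e^{-15\theta\phi(x)-3\theta\phi(y)}\big(\psi_-(y)+g(x)\big)\geq P\psi_-(x)+g(x)-Q(x). \]
Hence $\psi_-\geq(1-45\theta\beta)\phi$. By convexity of $F$,
\[ \Phi_p(k+\delta_x)-\Phi_p(k)\geq\theta\,\Psi_p(x;0,-k)\geq\theta\psi_-(x)\,\Phi_p(k). \]
Together with \eqref{eq:ratio}, \eqref{eq:psi} and $\phi\leq\beta$, this yields
\[ \Big|\log\frac{\Phi_p(k+\delta_x)}{\Phi_p(k)}-\theta\phi(x)\Big|\leq50\,\theta^2\beta\phi(x). \]
Sum along a shortest lattice path from $0$ to $k$. The tail bound \eqref{eq:tail} follows by Chernoff's method.
\end{proof}

\section{Sharp bounds on the ball}\label{s.ball}

Let $d\geq3$, let $P$ be simple random walk, and fix a constant sleep rate $0<\lambda<\infty$, with $p=\lambda/(1+\lambda)$. Write $B_r=\{x\in\Z^d:|x|<r\}$ and $B(x,r)=x+B_r$. A particle that steps to the outer boundary $\partial B_r$ falls into the sink. If $d\geq4$, fix any $\gamma\in(0,1)$, and if $d=3$, let $\gamma=1$. Put
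\[ \ell=\ell(r)=\begin{cases}(\log r)^{1/(2-\gamma)},&d\geq4,\\ (\log r)^3,&d=3.\end{cases} \]

\begin{theorem}\moniker{Mixing time and stationary density}\label{t.mix}
Consider the ARW process on $B_r$ with uniform driving, and let $N=\#B_r$. For each $\eps\in(0,1)$ there are $c,C>0$ such that the following hold for all large $r$.
\begin{itemize}
\item If $d\geq4$, then $\zeta_cN+c\,r^{d-1}\log r\leq\tmix(\eps)\leq\zeta_cN+C\,r^{d-1}\log r$.
\item If $d=3$, then $|\tmix(\eps)-\zeta_cN|\leq C\,r^2\log^3r$.
\end{itemize}
Moreover, for every $K$, the stationary state has $\zeta_cN+O(r^{d-1}\ell)$ particles with probability at least $1-r^{-K}$.
\end{theorem}

\begin{theorem}\moniker{Logarithmic fluctuations}\label{t.shape}
Let $A_n$ be the set of sites visited by $n$ active particles started at the origin of $\Z^d$. Define $r$ by $\zeta_c\omega_dr^d=n$, where $\omega_d$ is the volume of the unit ball. There are $c,C>0$ such that almost surely the following hold for all large $n$.
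\begin{itemize}
\item If $d\geq4$, then $B_{r-C\ell}\subset A_n\subset B_{r+C\log r}$ and $A_n\not\subset B_{r+c\log r}$.
\item If $d=3$, then $B_{r-C\ell}\subset A_n\subset B_{r+C\ell}$.
\end{itemize}
\end{theorem}

For $d\geq4$ the inner error is thus at most $(\log r)^{1/2+o(1)}$, while the outer error has exact order $\log r$. This asymmetry is absent from internal DLA, where both errors are $O(\sqrt{\log r})$ for $d\geq3$ \cite{AG,JLS}.

We use the following notation for a ball $D=B_R$ with $R\geq1$, and likewise for its translates. The \textbf{depth} of $x\in D$ is $\rho(x)=R+1-|x|$. Given a parameter $H\geq\log(R+2)$, define on $D$
\[ \cE=\cE^*=H\rho^\gamma\quad(d\geq4),\qquad\qquad\cE=H^2\rho,\quad\cE^*=H^3\rho\quad(d=3). \]
These functions are superharmonic on $D$, by concavity. Let $\zeta_D(x)$ be the stationary probability that $x$ is occupied.

We say that a bound holds \textbf{with overwhelming probability} (w.o.p.) if for each $K$ its constants can be chosen so that it fails with probability at most $e^{-KH}$. This notion allows union bounds over $D$. Constants may depend on $d,\lambda,\gamma,K$, but not on $R$ or $H$.

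\subsection{Green function estimates}

Write $G_b=G(\cdot,b)$ and $T=G1$. Optional stopping for $|x|^2$ gives $T\asymp R\rho$. The next lemma is a discrete form of the classical 3G inequality. Its proof uses the Harnack inequality, the gambler's ruin estimate for annuli, and the whole-space asymptotics
\begin{equation}\label{eq:green}
G_{\Z^d}(0,x)=\frac{2}{(d-2)\omega_d}|x|^{2-d}+O(|x|^{-d}),
\end{equation}
for which see \cite[Chapters 4 and 6]{Law}.

\begin{lemma}\moniker{Bubble bound}\label{l.green}
Let $\beta(b)=C\cE(b)/H$, with $C$ large. Then for all $b\in D$,
\[ G(G_b^2)\leq\beta(b)\,G_b\qquad\text{and}\qquad\sum_yG_b(y)^2\leq\beta(b). \]
\end{lemma}

\begin{proof}
Write $s=s(x,y)=|x-y|+1$. We first show that
\begin{equation}\label{eq:twosided}
G(x,y)\asymp s^{2-d}\Big(1\wedge\frac{\rho(x)}s\Big)\Big(1\wedge\frac{\rho(y)}s\Big).
\end{equation}
We may assume that $s$ is large. There is a ball of radius $s/100$ outside $D$ within distance $\rho(x)+C$ of $x$. So the walk from $x$ travels distance $s/4$ before leaving $D$ with probability at most $C\rho(x)/s$. Apply this at $x$ and, by symmetry of $G$, at $y$. Then \eqref{eq:green} gives the upper bound.

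For the lower bound, use an interior ball of radius $s/10$ that contains $x$ at depth at least $\min(\rho(x),s/10)-C$. (If $\rho(x)$ is bounded, first take a bounded number of steps inward.) The walk from $x$ reaches the concentric ball of half the radius, before leaving $D$, with probability at least $c(1\wedge\rho(x)/s)$. Do the same at $y$. Between the two smaller balls $G\geq cs^{2-d}$, by \eqref{eq:green} and a Harnack chain of bounded length.

Now let $q(x,y)=s^{d-2}(s+\rho(x))^2$. Since $|\rho(x)-\rho(y)|\leq s$, we have $q(x,y)\asymp q(y,x)$ and $q(x,b)\leq C(q(x,y)+q(y,b))$. Also \eqref{eq:twosided} reads $G(x,y)\asymp\rho(x)\rho(y)/q(x,y)$. Hence
\[ \frac{G(x,y)G(y,b)}{G(x,b)}\leq C\rho(y)^2\Big(\frac1{q(x,y)}+\frac1{q(y,b)}\Big)\leq C\big(s(x,y)^{2-d}+s(y,b)^{2-d}\big). \]
Multiply by $G(y,b)\leq Cs(y,b)^{2-d}(1\wedge\rho(b)/s(y,b))$ and sum over $y$, separating the terms according to whether $x$ or $b$ is nearer. Both $G(G_b^2)/G_b$ and $\sum_yG_b(y)^2$ are then at most
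\[ C\sum_{j\leq2R+1}j^{3-d}\Big(1\wedge\frac{\rho(b)}j\Big). \]
This is $O(1+\log\rho(b))$ for $d\geq4$, and $O(\rho(b)\log(R+2))$ for $d=3$.
\end{proof}

Let $\Gamma_b=P(G_b^2)-(PG_b)^2$. Since $PG_b=G_b-\delta_b$,
\begin{equation}\label{eq:square}
(I-P)(G_b^2)=(2G(b,b)-1)\delta_b-\Gamma_b.
\end{equation}
Call $Z$ \textbf{admissible} if $Z\geq\cE$ and $(I-P)Z\geq-1$ on $D$. Summing \eqref{eq:square} against such a $Z$ and using Lemma~\ref{l.green} gives
\begin{equation}\label{eq:gamma}
\ip{Z}{\Gamma_b}\leq CZ(b).
\end{equation}

\subsection{The stationary state is flat}

We now add just enough particles to make the stationary chain forget its state, and check that its potential barely moves. The remixing of a stationary sample was studied on an interval by Johnson, Junge and Meisel \cite{JJM}.

\begin{prop}\moniker{Flatness}\label{p.flat}
If $\eta$ has law $\pi$ on $D$, then w.o.p.
\[ |G(\eta-\zeta_D)|\leq C\cE\ \text{ on }D,\qquad\big||\eta|-\EE|\eta|\big|\leq CR^{(d+1)/2}H^2, \]
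where $|\eta|$ is the number of particles.
\end{prop}

\begin{proof}
Let $k$ be an independent Poisson configuration with mean $A(I-P)\cE$, where $A$ is a large constant. Put
\[ \eta_0=\eta(1_D),\qquad\eta_1=\eta(1_D+k),\qquad U=u(1_D+k)-u(1_D). \]
Since $G$ is bounded and $\cE\geq H$, Bernstein's inequality puts $Gk$ within $A\cE/4$ of $A\cE$ w.o.p. Given $k$, apply \eqref{eq:tail} with $g=\delta_b$, recalling that $\beta(b)H=C\cE(b)$. For $A$ large we get $A\cE/2\leq U\leq2A\cE$ on $D$ w.o.p.

In particular every site is visited w.o.p. Apply \eqref{eq:visit} conditionally on $\eta_0$ and $k$, noting that $\sum_{x,y}G(x,y)\leq CR^{d+2}$. This shows that $(\eta_0,\eta_1)$ can be coupled to agree w.o.p.\ with a pair of independent samples from $\pi$.

By \eqref{eq:balance}, Lemma~\ref{l.noise} with $\theta$ a small constant, and \eqref{eq:gamma}, w.o.p.
\[ |G(\eta_1-\eta_0)(b)|\leq Gk(b)+U(b)+C\ip{U}{\Gamma_b}+CH\leq C\cE(b). \]
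So two independent copies of $G\eta(b)$ are within $C\cE(b)$ of each other w.o.p. Since $0\leq G\eta\leq CR^2$, each is within $C\cE(b)$ of its mean w.o.p.

For the number of particles take $g=P(\cdot,z)$. Then $\phi=1$ and $\Gamma\leq g$, and we may take $\beta=\max T\leq CR^2$. W.o.p.\ $|k|\leq CR^{d-1}H^2$, so \eqref{eq:tail} gives $|\ip{g}{U}-|k||\leq CR^{(d+1)/2}H^2$. Lemma~\ref{l.noise} with $\theta=R^{-(d-1)/2}$ bounds the noise in \eqref{eq:balance} by the same quantity. Hence $||\eta_1|-|\eta_0||\leq CR^{(d+1)/2}H^2$ w.o.p., and we conclude as before.
\end{proof}

Next we treat nonstationary configurations. Call $M$ \textbf{scattered} if it is the sum of a Poisson configuration and finitely many terms $\delta_\xi$ with $\xi\in D\cup\{z\}$ random, all independent of each other and of the instructions in $D$.

\begin{prop}\moniker{The odometer solves a Poisson equation}\label{p.odom}
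Let $M$ be scattered with mean $\mu$, let $W=G(\mu-\zeta_D)$, and let $Z\geq|W|$ be admissible. Then w.o.p.
\[ u(M)\geq W-C\sqrt{\cE Z}\quad\text{on }D. \]
If $W\geq C\sqrt{\cE Z}$ on all of $D$, then w.o.p.\ also $u(M)\leq W+C\sqrt{\cE Z}$ on $D$.
\end{prop}

\begin{proof}
Let $w$ be the odometer of $1_D$ with all marks set to $0$, so that all particles walk to the sink. Shifting the arrows and marks at each $x$ by $w(x)$ gives instructions with the original law. Let $u^*$ be the odometer of $M$ for these instructions, and let
\[ \tilde u=u(1_D+M)-w. \]
Since $m(1_D,w)=0$, the function $w+u^*$ stabilizes $1_D+M$. So $\tilde u\leq u^*$. If $\tilde u\geq0$, then $\tilde u$ stabilizes $M$ for the shifted instructions, and so $\tilde u=u^*$. As $u^*$ has the law of $u(M)$, it suffices to show that $|\tilde u-W|\leq C\sqrt{\cE Z}$ w.o.p.

Let $\eta=\eta(1_D+M)$, which has law $\pi$. By \eqref{eq:balance} with $\phi=G_b$,
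\[ \tilde u(b)-W(b)=G(M-\mu)(b)-G(\eta-\zeta_D)(b)+\cN(w+\tilde u)-\cN(w). \]
Since $\mu=\zeta_D+(I-P)W$, it follows from \eqref{eq:square}, \eqref{eq:gamma} and Lemma~\ref{l.green} that $\ip{\mu}{G_b^2}\leq CZ(b)$. By Bernstein's inequality, the first term is $O(\sqrt{HZ(b)})$ w.o.p. The second is $O(\cE(b))$ by Proposition~\ref{p.flat}.

For the noise, let $\kappa=\max|\tilde u|/Z$, and use Lemma~\ref{l.noise} with $\theta=c\sqrt{H/Z(b)}$ and $c$ small. By \eqref{eq:gamma}, the noise is at most $(\kappa/2+C)\sqrt{HZ(b)}$ w.o.p. Since $H\leq\cE\leq Z$ and $|W|\leq Z$, these bounds together give $\kappa\leq C+\kappa/2$. So $\kappa$ is bounded, and the claim follows.
\end{proof}

\subsection{The critical density}

\begin{prop}\moniker{The stationary density is critical}\label{p.crit}
We have $|G(\zeta_D-\zeta_c)|\leq C\cE^*$ on $D$. Consequently Proposition~\ref{p.odom} remains true with $\zeta_D$ replaced by $\zeta_c$ and $\cE$ replaced by $\cE^*$ throughout.
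\end{prop}

\begin{proof}
The second assertion follows from the first on replacing $Z$ by $Z+C\cE^*$. We prove the first with some constant $\zeta\in[0,1]$ in place of $\zeta_c$, and then identify $\zeta$.

\emph{Step 1: Nested balls.} Let $D'=B(x,h)$ with $1\leq h\leq\rho(x)/4$, and let $G'$ be its Green function. We claim that
\begin{equation}\label{eq:nested}
S:=\max_{D'}|G'(\zeta_D-\zeta_{D'})|\leq C\cE(x).
\end{equation}
Write $e=\cE(x)$ and $\kappa=A(1+S/e)$, with $A$ a large constant. Note that $\cE\asymp e$ on $D'\cup\partial D'$, and that the error function of $D'$ is at most $e$.

Let $M$ be Poisson on $D$ with mean $\zeta_D+\kappa(I-P)\cE$. By Proposition~\ref{p.odom} with $W=Z=\kappa\cE$, w.o.p.\ $u(M)=\kappa\cE+O(\sqrt\kappa\,\cE)$. Choose deterministic nonnegative integer functions $v^\pm=\kappa\cE+O(\sqrt\kappa\,e)$ on $\partial D'$ such that w.o.p.\ $v^-\leq u(M)\leq v^+$ there. Let $M^\pm$ consist of the particles of $M$ in $D'$, together with those sent into $D'$ by the first $v^\pm(y)$ arrows at each $y\in\partial D'$. These configurations are scattered in $D'$. By locality, w.o.p.
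\[ u_{D'}(M^-)\leq u(M)\leq u_{D'}(M^+)\quad\text{on }D'. \]
By the maximum principle, the functions $W^\pm$ associated with $M^\pm$ in $D'$ are
\[ W^\pm=\kappa\cE+G'(\zeta_D-\zeta_{D'})+O(\sqrt\kappa\,e). \]
Since $S\leq\kappa e/A$, we have $W^\pm\asymp\kappa e$. Proposition~\ref{p.odom} in $D'$, with the constant function $Z=C\kappa e$, gives $u_{D'}(M^\pm)=W^\pm+O(\sqrt\kappa\,e)$ w.o.p. These events have a common point, so $S\leq C\sqrt\kappa\,e=C\sqrt{A(e^2+Se)}$. This implies \eqref{eq:nested}.

\emph{Step 2: A limiting density.} Let $K_h$ be the probability distribution proportional to $G_{B_h}(0,\cdot)$, and let $\bar\zeta_h=\ip{K_h}{\zeta_{B_h}}$. By \eqref{eq:nested},
\[ |K_h*\zeta_D(x)-\bar\zeta_h|\leq C\cE(x)/h^2. \]
Let $\eps_h=h^{\gamma-2}\log(h+2)$ for $d\geq4$, and $\eps_h=h^{-1}\log^2(h+2)$ for $d=3$. Take $D=B_{20h}$ with the smallest allowed $H$, and let $h\leq h'\leq2h$. Then $K_h*K_{h'}*\zeta_D(0)$ is within $C\eps_h$ of both $\bar\zeta_h$ and $\bar\zeta_{h'}$. Summing over dyadic scales, $\bar\zeta_h$ has a limit $\zeta$, and $|\bar\zeta_h-\zeta|\leq C\eps_h$.

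\emph{Step 3: Summing the errors.} Return to a general $D$, and let $f=G(\zeta_D-\zeta)$. For $x\in D$, let $x'$ be the point where the walk from $x$ exits $B(x,h)$, with $h=\max(1,\rho(x)/4)$. Then
\[ |f(x)-\EE f(x')|=|G_{B(x,h)}(\zeta_D-\zeta)(x)|\leq C\cE(x), \]
by Steps 1 and 2 if $\rho(x)\geq4$, and trivially otherwise.

We have $\EE\rho(x')\leq\rho(x)$. By the symmetries of the lattice, $|x'|\geq|x|+h/d$ with probability at least $c$, and on this event $\rho(x')\leq(1-\frac1{4d})\rho(x)$. Strict concavity therefore gives, for $0<\alpha<1$,
\[ \rho(x)^\alpha-\EE\rho(x')^\alpha\geq c\,\alpha(1-\alpha)\rho(x)^\alpha. \]
Iterate $x\mapsto x'$ until the sink is reached. The expected sum of $\rho^\alpha$ along this chain is at most $C\rho(x)^\alpha/(\alpha(1-\alpha))$. Take $\alpha=\gamma$ if $d\geq4$. If $d=3$, take $\alpha=1-1/(2H)$, so that $\rho\asymp\rho^\alpha$. In both cases $|f|\leq C\cE^*$.

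\emph{Step 4: $\zeta=\zeta_c$.} We may now use Proposition~\ref{p.odom} with $\zeta$ and $\cE^*$. Take the smallest allowed $H$, so that $\cE^*=o(R^2)$. Start i.i.d.\ Poisson$(\mu)$ particles on $\Z^d$. If $\mu>\zeta$, then taking $Z=CR^2$ shows that the odometer in $B_R$ is w.o.p.\ at least $(\mu-\zeta-o(1))R^2$ at the origin. So the system does not stabilize.

Suppose $\mu<\zeta$. On $D=B_{2R}$ let
\[ W(x)=\frac\eps4\Big(R^2+\frac{|x|^4}{R^2}\Big). \]
This polynomial has discrete Laplacian $O(\eps)$ on $D$, and exceeds $4\eps R^2$ on $\partial D$. Let $M$ consist of the Poisson particles in $D$ and those sent into $D$ by the first $\lfloor4\eps R^2\rfloor$ arrows at each site of $\partial D$. For small $\eps$, its mean is at most $\zeta+(I-P)W$, where as usual $W$ is set to zero off $D$. Add independent Poisson particles to obtain equality. Proposition~\ref{p.odom} with $Z=CR^2$ shows that for large $R$, w.o.p.,
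\[ u(M)\leq W+o(R^2)\leq\eps R^2\quad\text{on }B_R\cup\partial B_R. \]
By Borel--Cantelli this holds for all dyadic $R$ beyond some random $R_0$. Now stabilize the Poisson configuration in $B_{2^j}$, and use locality to descend through the dyadic scales. The odometer at the origin is at most $\eps R_0^2$, whatever $j$ is. So the system stabilizes, and $\zeta=\zeta_c$.
\end{proof}

From now on we use Proposition~\ref{p.odom} in the form given by Proposition~\ref{p.crit}.

\subsection{Upper bound on mixing}\label{s.upper}

Take $D=B_r$ and $H=\log(r+2)$. Let $M$ consist of the first $t$ driving particles, with $t=\lceil N(\zeta_c+a/r)\rceil$ and $a\geq1$. Then
\[ W=(t/N-\zeta_c)\,T\asymp a\rho. \]
Take $a=CH$ if $d\geq4$, and $a=CH^3$ if $d=3$, so that $W$ is at least a large multiple of $\cE^*$. By Proposition~\ref{p.odom} with $Z=W$, w.o.p.\ $u(M)>0$ everywhere. Initial sleeping particles only increase the odometer, so \eqref{eq:visit} proves the upper bounds on $\tmix$ in Theorem~\ref{t.mix}.

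To count particles, let $\chi=\Theta(\rho/\ell)$, where $\Theta$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Both $1-\chi$ and $(I-P)\chi$ are supported in the layer $\Lambda=\{\rho\leq2\ell+1\}$, and $(I-P)\chi=O(\ell^{-2})$. If $(I-P)f=O(1)$, then writing $1=(1-\chi)+\chi$ and summing by parts gives
\begin{equation}\label{eq:layer}
|\ip{1}{(I-P)f}|\leq Cr^{d-1}\Big(\ell+\ell^{-1}\max_\Lambda|f|\Big).
\end{equation}
Apply this to $f=G(\zeta_D-\zeta_c)$, noting that $\cE^*\leq C\ell^2$ on $\Lambda$. We get $\EE|\eta|=\zeta_cN+O(r^{d-1}\ell)$. With Proposition~\ref{p.flat}, this proves the last assertion of Theorem~\ref{t.mix}. It also proves the lower bound for $d=3$, because the chain started empty has at most $t$ particles at time $t$.

\subsection{The point source}

The outer bound needs a way to rule out thin tentacles. In the \textbf{trap model}, the marks at each site are all equal to a single Bernoulli$(p)$ variable, independently for different sites. A \textbf{trap} is a site whose marks are $1$, so it keeps one particle and lets the others pass. The following comparison is a form of the weak stabilization argument of Stauffer and Taggi \cite{ST}.

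\begin{lemma}\label{l.trap}
Given the arrows, the odometer of ARW is stochastically dominated by that of the trap model.
\end{lemma}

\begin{proof}
Change the marks one site at a time. Fix all instructions except the marks at $x$, and let $u^0,u^1$ be the odometers with those marks all $0$ or all $1$. Always $u\leq u^0$. If $s_x(u^1(x))=1$, which has probability $p$, then $u^1$ is stabilizing, so $u\leq u^1$.
\end{proof}

In the trap model, whether $x$ is visited is independent of whether it is a trap, and a visited trap keeps a particle. Exhausting $\Z^d$ by finite sets, we get
\begin{equation}\label{eq:apriori}
\EE\,\#A_n\leq n/p.
\end{equation}
The next proof adapts a shell argument from internal DLA \cite{AG,DLYY}.

\begin{lemma}\moniker{No thin tentacles}\label{l.tentacle}
There are $b,c,C>0$ with the following property. If $B=B(x_0,h)$ is initially empty, then
\[ \PP\big(x_0\text{ is visited and }u\leq bh^2\text{ on }\partial B\big)\leq Ce^{-ch}. \]
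\end{lemma}

\begin{proof}
By locality and Lemma~\ref{l.trap}, it suffices to treat the trap model in $B$, started with $2d\lfloor bh^2\rfloor$ particles at each site of $B$ adjacent to $\partial B$. By least action we may move particles past empty traps. We must bring each particle to the sink or to a trap of its own without touching $x_0$.

First move each particle until it is killed or enters $B(x_0,h/2)$. The latter has probability at most $C/h$. So the number $k_0$ of survivors is at most $Cbh^d$, except with probability $Ce^{-ch}$.

Let $r_0=h/2$. Given $k_j\geq1$ survivors, let $w=C_1k_j^{1/d}$ and $r_{j+1}=r_j-w$. We declare failure if $r_{j+1}<2$. Otherwise, move the survivors one at a time until they are killed or enter $B(x_0,r_{j+1})$. Each is allowed one \emph{test}: the first time it stands on an untested site of the shell $\{r_{j+1}\leq|x-x_0|<r_j\}$, we look at that site, and leave the particle there if it is a trap. Let $k_{j+1}$ be the number that reach $B(x_0,r_{j+1})$.

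At most $k_j$ sites of this shell are ever tested. From the middle of the shell, a walk stays inside it for $\lfloor cw^2\rfloor$ steps with probability at least $3/4$. It is then at a tested site with probability at most $Ck_jw^{-d}$, which is at most $1/4$ if $C_1$ is large. So each particle, given the past, survives with probability at most $1-p/2$.

Hence $k_{j+1}\leq(1-p/4)k_j$ except with probability $e^{-ck_j}$, and always $k_{j+1}\leq k_j$. It follows that for small $\eps>0$,
\[ \exp\Big(k_j^{1/d}+\eps\sum_{i<j}k_i^{1/d}\Big) \]
is a supermartingale. Failure requires $C_1\sum_{i\leq j}k_i^{1/d}>h/2-2$ for some $j$. On $\{k_0\leq Cbh^d\}$ this has probability at most $C\exp((Cb)^{1/d}h-\eps h/(2C_1))$. Choose $b$ small.
\end{proof}

\begin{proof}[Proof of the inclusions in Theorem~\ref{t.shape}]
We show that each inclusion fails with probability at most $n^{-2}$, so that Borel--Cantelli applies.

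\emph{Inner bound.} Take $D=B_r$, $H=\log(r+2)$ and $W=G(n\delta_0-\zeta_c)$. By \eqref{eq:green} and the maximum principle,
\[ W(x)=nG_{\Z^d}(0,x)+\zeta_c|x|^2-\zeta_c\frac{d}{d-2}r^2+O(1). \]
For $|x|\geq r/2$ this is, up to $O(1)$, a function of $|x|$ that vanishes to second order at $r$ and has second derivative at least $2\zeta_c$. For $|x|<r/2$, superharmonicity of $G_{\Z^d}$ gives $W\geq(\zeta_c\frac{2^{d-1}-d}{d-2}-o(1))r^2$. So $W\geq c\rho^2-C$ on $D$.

Apply Proposition~\ref{p.odom} with $Z=W+C\cE^*$. W.o.p.\ the odometer in $D$ is positive wherever $W$ exceeds a large multiple of $\cE^*$, and this includes all sites with $\rho\geq C\ell$. Removing the sink only increases the odometer.

\emph{Outer bound.} Since $A_n$ is connected, \eqref{eq:apriori} lets us assume $A_n\subset B_{r^{4d}}$. Take $H=5d\log r$. By the spherical asymptotics of the divisible sandpile \cite[Theorem 1.3]{LP}, there is a function $v\geq0$, supported in $B_{r+C_0}$, with
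\[ n\delta_0-(I-P)v\leq\zeta_c\quad\text{on }\Z^d. \]
For an integer $s$ with $C_0\leq s\leq r^{4d}$, take $D=B_{r+s}$ and $W=Z=v+A\cE^*$, where $A$ is large. Then $\zeta_c+(I-P)W\geq n\delta_0$, so we can add Poisson particles to $n\delta_0$ to obtain this mean. By Proposition~\ref{p.odom}, w.o.p., for all such $s$ at once,
\begin{equation}\label{eq:outside}
u_D(n\delta_0)\leq2A\cE^*\quad\text{on }D\setminus B_{r+C_0}.
\end{equation}

Now let $s$ be the least positive integer with $A_n\subset B_{r+s}$, and suppose that $s\geq C_2\max(\ell,\log r)$. The odometer $u$ on $\Z^d$ equals $u_D$, and some $x_0$ with $r+s-1\leq|x_0|<r+s$ is visited. The ball $B(x_0,s/2)$ and its boundary avoid $B_{r+C_0}$. If $C_2$ is large, \eqref{eq:outside} gives $u\leq b(s/2)^2$ on that boundary. By Lemma~\ref{l.tentacle}, the probability that such $s$ and $x_0$ exist is at most
\[ \sum_{s\geq C_2\log r}C(r+s)^de^{-cs}, \]
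which is $o(n^{-2})$ for large $C_2$.
\end{proof}

\subsection{Lower bounds}

Assume $d\geq4$, so that $\ell=o(\log r)$. Write $x=(x_1,x')$ with $x'\in\Z^{d-1}$, and let $e_1,e_2$ be the first two coordinate vectors.

\begin{proof}[Proof that $A_n\not\subset B_{r+c\log r}$]
Consider the sites $y=(\lfloor r-C\ell-2\rfloor,y')$ with $|y'|\leq\sqrt r$. There are at least $r$ of them, and by the inner bound we may assume that all are visited. Let $L=\lfloor c_1\log r\rfloor$. Call $y$ a \emph{chute} if each of $y,y+e_1,\ldots,y+(L-1)e_1$ has $s_x(0)=0$ and first arrow in direction $e_1$. These events are independent. Each has probability $((1-p)/2d)^L\geq r^{-1/2}$ if $c_1$ is small. So a chute exists except with probability $e^{-\sqrt r}$. If a chute $y$ is visited, then so is $y+Le_1$, which lies outside $B_{r+(c_1/2)\log r}$.
\end{proof}

For mixing, we show that many boundary sites are still unvisited after $c\,r^{d-1}\log r$ surplus particles have been added. By Lemma~\ref{l.add}, this forces the number of particles to keep growing.

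\begin{proof}[Proof of the lower bound in Theorem~\ref{t.mix} for $d\geq4$]
Start the chain empty on $D=B_r$, and take $H=\log(r+2)$. Let $a=c_0\log r$, where $c_0\leq1$ will be chosen below. Put $t_1=\lceil\zeta_cN+ar^{d-1}\rceil$ and $t_2=t_1+\lceil r^{d-1}\rceil$. Let $u$ be the total odometer at time $t_2$.

\emph{Step 1: The odometer near the boundary.} Add Poisson particles with mean $A(I-P)\cE$, and apply Proposition~\ref{p.odom} with $W=Z=(t_2/N-\zeta_c)T+A\cE$. This gives $u\leq2W$ w.o.p. Since $\EE u^2$ is at most polynomial in $r$, we get $\EE u\leq C(a\ell+\ell^2)$ on the layer $\Lambda$. Also $(I-P)\EE u=t_2/N-\EE\sigma_{t_2}$ is bounded. By \eqref{eq:layer}, for large $r$,
\[ \sum_xP(x,z)\,\EE u(x)=\ip{1}{(I-P)\EE u}\leq Car^{d-1}. \]
Neighbors $x,y\in D$ satisfy $\EE u(x)\leq2d(\EE u(y)+1)$. So for any fixed $C_0$,
\begin{equation}\label{eq:flux}
\sum_{\rho(x)\leq C_0}\EE u(x)\leq Car^{d-1},
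\end{equation}
with $C$ independent of $c_0$.

\emph{Step 2: Unvisited sites.} For each $y'\in(3\Z)^{d-1}$ with $|y'|\leq r/2$, let $y=(y_1,y')$ be the site of $D$ with largest $y_1$. Let $\mathcal Y$ be the set of these sites, and let
\[ S_y=\{x\in D\setminus\{y\}:|x'-y'|\leq1,\ x_1\geq y_1-1\}. \]
The sets $S_y$ are disjoint, have at most $C_1$ elements each, and lie at bounded depth. All neighbors of $y$ in $D$ belong to $S_y$. Assign the direction $e_2$ to $y-e_1$, and $e_1$ to the other sites of $S_y$. These directions lead to the sink without leaving $S_y$.

Let $L=\lceil A_0a\rceil$, and let $\Pi_y$ be the event that the first $L$ arrows at every site of $S_y$ follow the assigned direction. Thin these events with independent coins so that each has probability $\alpha=(2d)^{-C_1L}$. They are independent of each other and of the driving.

Stabilize the driving particles in $D\setminus(S_y\cup\{y\})$, stopping particles that enter $S_y$. Let $I_y$ be the number that enter, plus the number of driving particles placed in $S_y$. Then $I_y$ is independent of $\Pi_y$, and $\sum_{y\in\mathcal Y}\EE I_y\leq Car^{d-1}$ by \eqref{eq:flux}. Suppose that $\Pi_y$ holds, that $I_y\leq L$, and that no driving particle is placed at $y$. Sending the $I_y$ particles along the assigned directions then gives a stabilizing function that never touches $y$. So $y$ is unvisited.

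Assume $\alpha\geq r^{-1/5}$. By Chebyshev's inequality, with probability $1-o(1)$ at least $c\alpha r^{d-1}$ sites $y\in\mathcal Y$ satisfy $\Pi_y$ and receive no driving particle. The expected number of $y$ satisfying $\Pi_y$ and $I_y>L$ is at most $C\alpha r^{d-1}/A_0$. Choose $A_0$ large in terms of $\eps$, and then $c_0$ small enough that indeed $\alpha\geq r^{-1/5}$. By Markov's inequality, with probability at least $(1+\eps)/2$, at least $cr^{d-6/5}$ sites of $\mathcal Y$ are unvisited at time $t_2$. They are also unvisited at all earlier times.

\emph{Step 3: Growth of the particle number.} By Proposition~\ref{p.flat}, there is an integer interval $[n_-,n_+)$ of length at most $Cr^{(d+1)/2}\log^2r$ that contains the stationary particle number with probability $1-o(1)$. Let $h(\eta)$ be $|\eta|$ truncated to $[n_-,n_+]$. A particle added at an empty site $y$ falls asleep at once with probability $p$, and otherwise jumps. As $h$ is increasing in the number of particles,
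\[ J_yh(\eta)\geq p\,P(y,z)\,1_{\{n_-\leq|\eta|<n_+\}}\qquad\text{whenever }\eta(y)=0. \]

Suppose that $\sigma_{t_1}$ is within distance $\eps$ of $\pi$. Then so is $\sigma_t$ for all $t\geq t_1$. Thus for $t_1\leq t<t_2$, with probability at least $(1-\eps)/2-o(1)$, we have $|\sigma_t|\in[n_-,n_+)$ and the event of Step 2 occurs. Apply \eqref{eq:add} with $\sigma$ equal to the first $t$ driving particles, and average over $x$. Unvisited sites are empty, and $\sum_xG(x,y)=T(y)\geq cr$, so
\[ \EE h(\sigma_{t+1})-\EE h(\sigma_t)\geq c(1-\eps)\,\frac rN\,r^{d-6/5}. \]
Summing over $t$ gives $n_+-n_-\geq c(1-\eps)r^{d-6/5}$. This is false for large $r$, because $d-\frac65>\frac{d+1}2$ when $d\geq4$. Hence $\tmix(\eps)>t_1$.
\end{proof}

\section{Conjectures}\label{s.conj}

Theorem~\ref{t.conc} charges a full particle for each site where sleep is switched off. In low dimensions these charges should mostly cancel. Without that cancellation we lose logarithms for $d=3$, and the bubble is too large for our argument when $d=2$.

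\begin{conjecture}\moniker{Low dimensions}
For $d=2,3$, both $(\tmix(\eps)-\zeta_cN)/r^{d-1}$ and the outer error of the point source aggregate have order $\log r$.
\end{conjecture}

In high dimensions, the inequalities for $\psi$ and $\psi_-$ are approximate versions of the equation $-\Delta v=g+\sigma v^2$ that governs the occupation measure of super-Brownian motion.

\begin{conjecture}\moniker{Scaling limit of avalanches}
Let $d\geq5$, and add $\lfloor r^2\rfloor$ particles at the origin to the stationary state on $B_r$. The resulting odometer, with space scaled by $r$ and mass by $r^4$, converges in law to the total occupation measure of a super-Brownian motion killed on leaving the unit ball. The sleep rate affects only the branching rate of the limit.
\end{conjecture}

\end{document}
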